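\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathrm{M}}
\newcommand{\DN}{\Delta_p^{\mathrm N}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Twice differentiability for normalized $p$-Laplace equations]{Lipschitz gradient and everywhere twice differentiability for parabolic normalized $p$-Laplace equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{normalized $p$-Laplacian; Hessian estimate; uniqueness of blow-ups; critical set}
\subjclass[2020]{35K55, 35B65, 35D40}

\begin{abstract}
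We consider viscosity solutions of $u_t-\DN u=f$ with H\"older continuous $f$. For $p$ near $2$, their gradient is known to be H\"older continuous with an exponent tending to $1$ as $p\to2$. We prove that, in every dimension, there is a fixed interval $2-\eps_0(n)\le p<2$ on which the gradient is Lipschitz, the solution has a second order Taylor expansion at every point, and the equation holds pointwise. At a critical point the Hessian is a multiple of an orthogonal projection. For stationary solutions, the critical set in $\{f\ne0\}$ splits into strata that lie locally in $C^1$ manifolds. These results are counterparts of the theorem of Colding and Minicozzi on the arrival time of mean curvature flow, which is the case $p=1$. The regularity fails for every $p>2$, and the Hessian admits no a priori modulus of continuity.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the second order regularity of viscosity solutions to
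\begin{equation}\label{eq}
u_t-\DN u=f\quad\text{in }Q_1,\qquad
\DN u:=\Delta u+(p-2)\Big\langle D^2u\frac{Du}{|Du|},\frac{Du}{|Du|}\Big\rangle .
\end{equation}
This is the heat equation for $p=2$ and the level set equation of mean curvature flow for $p=1$. For $1<p<\infty$ it is uniformly parabolic, but unless $p=2$ its coefficients are discontinuous at $Du=0$.

H\"older continuity of $Du$ is due to Jin--Silvestre \cite{JS17} for $f=0$ and to Attouchi--Parviainen \cite{AP18} for bounded $f$; see \cite{APR17} for the stationary problem and \cite{IJS19} for degenerate and singular versions. When $f=0$, second derivatives exist in $L^2$ for a range of $p$ \cite{HL20,DPZZ20}, and Lee--Yun \cite{LY26} proved that $u_t$ is bounded. Andrade--Santos \cite{AS22} showed that any gradient H\"older exponent below $1$ is attained if $p$ is close enough to $2$, and Wang--Zhang--Jiang \cite{WZJ26} extended this to $u_t-|Du|^\gamma\DN u=f$ with $(p,\gamma)$ near $(2,0)$. In both papers the range of $p$ depends on the exponent. They leave open whether the gradient is Lipschitz for some $p\neq2$, and whether \eqref{eq} then holds pointwise.

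More is known for $p$-harmonic functions with $p<2$. They are $C^2$ in the plane by Iwaniec--Manfredi \cite{IM89}. Behn--Diening--Nowak \cite{BDN26} obtained the same for $n=3$, $p\ge4/3$ and for $n=4$, $p\ge200/101$. These results rest on a gap: at a critical point the function decays faster than quadratically. Equation \eqref{eq} has no such gap. If $P$ is an orthogonal projection of rank $k\geq 1$ and $\lambda\in\R$, then
\begin{equation}\label{cyl}
\tfrac\lambda2|Px|^2+\lambda(k+p-2)t
\end{equation}
solves \eqref{eq} with $f=0$. A solution could thus resemble \eqref{cyl} at all small scales while $\lambda$ diverges or $P$ keeps turning.

Our main theorem rules out both possibilities.

\begin{theorem}\label{main}
For every $n\ge2$ there is $\eps_0=\eps_0(n)>0$ with the following property. Let $2-\eps_0\le p<2$, $\alpha\in(0,1)$, $f\in C^{\alpha,\alpha/2}(Q_1)$, and let $u$ be a bounded viscosity solution of \eqref{eq}.
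\begin{enumerate}[label=\rm(\roman*)]
\item $Du$ is locally Lipschitz in $x$, $u$ is locally Lipschitz in $t$, and
\[
\|D^2u\|_{L^\infty(Q_{1/2})}+\|u_t\|_{L^\infty(Q_{1/2})}
\le C(n,\alpha)\big(\|u\|_{L^\infty(Q_1)}+\|f\|_{C^{\alpha,\alpha/2}(Q_1)}\big).
\]
\item At every $X_0\in Q_1$ there are a number $u_t(X_0)$ and a symmetric matrix $D^2u(X_0)$ such that
\begin{align*}
u(X_0+(x,t))={}&u(X_0)+Du(X_0)\cdot x+u_t(X_0)t\\
&+\tfrac12\langle D^2u(X_0)x,x\rangle+o(|x|^2+|t|).
\end{align*}
\item If $Du(X_0)\ne0$, then \eqref{eq} holds classically at $X_0$. If $Du(X_0)=0$, there are $\lambda\in\R$ and an orthogonal projection $P$ of rank $k\ge1$ with
\[
D^2u(X_0)=\lambda P,\qquad u_t(X_0)-f(X_0)=(k+p-2)\lambda .
\]
Thus \eqref{eq} holds at $X_0$ with any unit vector in the range of $P$ in place of $Du/|Du|$.
\end{enumerate}
\end{theorem}

For the normalized $p$-Poisson equation we also describe the critical set.

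\begin{theorem}\label{strata}
Let $p$ be as above, $f\in C^\alpha(B_1)$, and let $v$ be a viscosity solution of $-\DN v=f$ in $B_1$. Then $v\in C^{1,1}_{\rm loc}(B_1)$ and $v$ is twice differentiable everywhere. The set $\{Dv=0,\ f\ne0\}$ is the disjoint union of sets $\Sigma_1,\dots,\Sigma_n$, where
\[
D^2v(x)=-\frac{f(x)}{k+p-2}\,P_x\quad\text{for }x\in\Sigma_k
\]
and $P_x$ is an orthogonal projection of rank $k$, continuous in $x\in\Sigma_k$. Near each of its points, $\Sigma_k$ is contained in a $C^1$ submanifold of dimension $n-k$.
\end{theorem}

For $p=1$ and $f=1$, the stationary equation describes the arrival time of a mean convex flow. Colding--Minicozzi \cite{CM16} proved that the arrival time is twice differentiable everywhere, with the same form of the Hessian at critical points. Their proof uses Huisken's monotonicity formula and the \L ojasiewicz inequalities of \cite{CM15}. We know of no analogue of these tools for \eqref{eq}.

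\begin{remark}
Theorem \ref{main} is sharp in three respects.

(a) For every $p>2$, (i) and (ii) fail with $f=0$, since there is a planar $p$-harmonic function that is homogeneous of degree in $(1,2)$; see \cite{IM89}.

(b) For $u_t=|Du|^\gamma\DN u$ with $\gamma>0$ they fail because of the solution $|x_1|^{(2+\gamma)/(1+\gamma)}+ct$.

(c) For no $p\in(1,2)$ can (i) be improved to a modulus of continuity for $D^2u$. Given $\eta\in(0,1)$, let $V(0)=V'(0)=0$ and
\[
\Big(1-(2-p)\frac{(V')^2}{(V')^2+\eta^2}\Big)V''=1 .
\]
The functions $V(x_1)+\eta x_2+t$ are uniformly bounded solutions of \eqref{eq} with $f=0$. They satisfy $V''(0)=1$ and $V''(\eta)\ge2/p$.
\end{remark}

\begin{remark}
The number $\eps_0$ comes from compactness, and we do not reach the whole range $1<p<2$. In that range even the boundedness of the Hessian of $p$-harmonic functions is open for $n\ge3$; compare \cite[Conjecture 1.1]{BDN26}. For $f=0$ and $n\le4$, the bound (i) could also be approached through \cite{LY26} and \cite{BDN26}. Those results do not address (ii) or (iii).
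\end{remark}

\subsection{Ideas of proof of Theorem \ref{main}}
We follow the quadratic part $U$ of $u$ from scale to scale, as is done for obstacle-type problems in \cite{ASW12,ALS13}. Put $\eps=2-p$ and $M=D^2U$. Up to a constant, the remainder $u-U$ solves a linear equation with the source
\[
\eps\big(\lambda_{\max}(M)-\langle M\nu,\nu\rangle\big),\qquad \nu=Du/|Du| .
\]
This source is nonnegative because $p<2$. Along a top eigendirection of $M$ it is a bump centred at the origin, and so it lowers $\lambda_{\max}(M)$ at the next scale. A related first order effect of $p-2$ on harmonic quadratics is used for $p>2$ by Lee--Lee \cite{LL26} and Lee--Oh \cite{LO26}. There are three difficulties.

\begin{enumerate}[label=\roman*)]
\item Near \eqref{cyl} the source is arbitrarily small and concentrates near $\ker P$, so errors of order $o(\eps)$ are too large. We divide by the size of the remainder and allow the limiting source to be a measure. Its singular part is nonnegative and lives on a subspace, as in the second blow-up of Figalli--Serra \cite{FS19}. It turns out to lower $\lambda_{\max}(M)$ as well.

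\item The change of $M$ sees the source only at negative times. We must show that a source that is negligible there is negligible everywhere. For this we trap the remainder between two multiples of one radial corrector. In rank two the corrector depends on $\eps$ in an essential way.

\item There is no geometric decay to iterate. Instead, we show that the decrease of $\|M\|$ pays for the whole change of $M$. The path of $M$ then has finite length, which gives boundedness and convergence together.
\end{enumerate}

\subsection{Structure of the paper}
Section \ref{S2} contains the preliminaries. Section \ref{S3} proves the compactness statement, and Section \ref{S4} turns it into a one-step estimate. This is iterated in Section \ref{S5}. The theorems are proved in Section \ref{S6}.

\subsection{Notation}
\begin{itemize}
\item $Q_r(X_0):=B_r(x_0)\times(t_0-r^2,t_0]$ for $X_0=(x_0,t_0)$, and $Q_r:=Q_r(0)$.
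\item $\|M\|$ is the operator norm of a symmetric matrix $M$.
\item $\eps:=2-p$ always lies in $[0,1/2]$.
\item A unit vector $\nu$ is a \emph{direction} of $\xi\in\R^n$ if $\xi=|\xi|\nu$. Every unit vector is a direction of $0$.
\item $L_\nu\varphi:=\varphi_t-\Delta\varphi+\eps\langle D^2\varphi\,\nu,\nu\rangle$.
\end{itemize}

\section{Preliminaries}\label{S2}

\subsection{Viscosity solution}
The usual definition \cite{JS17,AP18} can be stated as follows.

\begin{definition}
A continuous function $u$ is a viscosity solution of \eqref{eq} if, whenever a smooth $\varphi$ touches $u$ from above (below) at $X$, there is a direction $\nu$ of $D\varphi(X)$ with $L_\nu\varphi(X)\le f(X)$ (respectively $\ge f(X)$).
\end{definition}

As usual, it is enough that $\varphi$ touches $u$ in a backward cylinder $Q_r(X)$. The differential inequalities below are meant in the viscosity sense, and $|A|\le B$ stands for the two inequalities $\pm A\le B$.

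We use the following known facts. If $v_t-\Delta v\le\frac12\|D^2v\|+K|Dv|+b$ in $Q_\rho$ with constants $K,b\ge0$, the local maximum principle gives
\[
\sup_{Q_{\rho/2}}v\le C(n,K,\rho)\Big(\fint_{Q_\rho}v^++b\Big).
\]
Under the two-sided inequality, the Krylov--Safonov interior H\"older estimate holds; see \cite{W92,KST19}. Finally, functions in the parabolic Pucci class with bounded right-hand side satisfy interior $C^{1+\beta,(1+\beta)/2}$ estimates, for a fixed $\beta\in(0,1)$, if the ratio of the ellipticity constants is close enough to $1$ \cite{LY24}.

\begin{lemma}\label{lin}
There is $\eps_1(n)>0$ such that if $\eps\le\eps_1$, $\kappa\in\R$, $b\ge0$ and
\[
|w_t-\Delta w-\kappa|\le\eps\|D^2w\|+b\quad\text{in }Q_1,
\]
then
\[
|\kappa|+\|w\|_{C^{1+\beta,(1+\beta)/2}(Q_{1/2})}\le C(n)\Big(\fint_{Q_1}|w|+b\Big).
\]
\end{lemma}

\begin{proof}
The quoted results bound the norm of $w$ by $C(\fint_{Q_1}|w|+b+|\kappa|)$. Let $H=\|w\|_{L^\infty(Q_{1/2})}$. Vertical translates of $\pm9H(|x|^2-t)$ touch $w$ in $Q_{1/2}$, so $|\kappa|\le CH+b$. By interpolation, $H\le\sigma|\kappa|+C_\sigma(\fint_{Q_1}|w|+b)$ for every $\sigma>0$. Choose $\sigma$ small.
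\end{proof}

\subsection{Scaling and the quadratic part}
Equation \eqref{eq} keeps its form under rotations, under multiplication by real constants, and under
\[
Tv(x,t):=4v(x/2,t/4).
\]
For functions on $\R^n\times(-\infty,0]$ put
\[
\|v\|_*:=\sup_{R\ge1}R^{-5/2}\fint_{Q_R}|v| .
\]
Let $G(x,t)=(4\pi|t|)^{-n/2}e^{-|x|^2/(4|t|)}$ for $t<0$, so that $G_t+\Delta G=0$. Fix $0\le\phi\in C_c^\infty(-1,-\frac12)$ with $\int\phi=1$. For $\|v\|_*<\infty$ define
\[
\M[v]:=\iint\phi(t)\,v(x,t)\,D^2G(x,t)\,dx\,dt .
\]
Let $\chi(t):=\int_{4t}^t\phi$. Then $0\le\chi\in C_c^\infty(-1,-\frac18)$ and $\chi'(t)=\phi(t)-4\phi(4t)$. A change of variables and an integration by parts give
\begin{equation}\label{duh}
\M[Tv]-\M[v]=\big\langle v_t-\Delta v,\ \chi D^2G\big\rangle
\end{equation}
in the sense of tempered distributions.

Let $\mathcal P$ be the space of polynomials $c+\ell\cdot x+\tau t+\frac12\langle Mx,x\rangle$. Define $\Pi v\in\mathcal P$ by requiring that $D^2\Pi v=\M[v]$ and that $v-\Pi v$ be orthogonal on $Q_1$ to $1,t,x_1,\dots,x_n$. Then $\Pi$ is a bounded linear projection onto $\mathcal P$ that commutes with rotations. It is continuous along sequences that are bounded in $\|\cdot\|_*$ and converge in every $L^1(Q_R)$. The excess of $v$ is
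\[
E[v]:=\|v-\Pi v\|_* .
\]
Since $T$ maps $\mathcal P$ to itself and preserves Hessians there, $w=v-\Pi v$ satisfies
\begin{equation}\label{Tw}
\M[Tv]-\M[v]=\M[Tw],\qquad E[Tv]=\|Tw-\Pi Tw\|_* .
\end{equation}
In particular, for some $C_0=C_0(n)\ge1$,
\begin{equation}\label{triv}
\|\M[Tv]-\M[v]\|+E[Tv]\le C_0E[v].
\end{equation}

By interior estimates, a caloric function with finite norm $\|\cdot\|_*$ belongs to $\mathcal P$. Hence, for a constant $\kappa$,
\begin{equation}\label{liou}
\|W\|_*<\infty,\quad \Pi W=0,\quad W_t-\Delta W=\kappa
\quad\Longrightarrow\quad W=0,\quad\kappa=0 .
\end{equation}

\section{Uniform compactness}\label{S3}

\subsection{Inequalities that degenerate on a hyperplane}
Put $h(s,\xi):=\min\{1,|\xi|^2/s^2\}$ for $s\neq0$, and $h(0,\xi):=1$. For constants $a\in\R$, $b\ge0$ and $0\le\delta\le1/30$, consider
\begin{equation}\label{star}
v_t-\Delta v\le\eps\|D^2v\|+\delta\,h(x_1-a,Dv)+b .
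\end{equation}
The term $\delta h$ can be removed by bending the test functions. For $\Lambda>0$ let
\[
\psi_\Lambda(x):=-4\delta\Lambda\int_0^{x_1-a}\arctan(s/\Lambda)\,ds\le 0 .
\]
Then $|D\psi_\Lambda|\le2\pi\delta\Lambda\le\Lambda/4$. Moreover, for $|\xi|\le\Lambda$,
\[
-\partial_{11}\psi_\Lambda=\frac{4\delta\Lambda^2}{(x_1-a)^2+\Lambda^2}\ge2\delta\,h(x_1-a,\xi).
\]
Since $\eps\le1/2$, we obtain the following. If $v$ satisfies \eqref{star} and $\varphi+\psi_\Lambda$ touches $v$ from above at a point where $|D\varphi|\le\Lambda/2$, then at that point
\begin{equation}\label{bend}
\varphi_t-\Delta\varphi\le\eps\|D^2\varphi\|+b .
\end{equation}

\begin{lemma}\label{hyp}
{\rm(i)} If $v$ is continuous and satisfies \eqref{star} in $Q_{2R}$, then
\[
\sup_{Q_R}v\le C(n)\Big(\fint_{Q_{2R}}v^++R^2b\Big).
\]
{\rm(ii)} Let continuous functions $v_j$ satisfy \eqref{star} in an open set $O$, with $\eps_j,\delta_j\to0$ and $a_j$ bounded. Let $B_j>0$ and $b_j/B_j\to0$. Suppose that $v_j/B_j\to V$ in $L^1_{\rm loc}(O)$, and locally uniformly outside a closed null set. Then $V_t-\Delta V\le0$ in $O$ in the sense of distributions.
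\end{lemma}

\begin{proof}
(i) Translations and parabolic scaling preserve \eqref{star}, changing only $a$. By the standard iteration on nested cylinders, it suffices to prove that
\begin{equation}\label{half}
v(0)\le\tfrac12\sup_{Q_1}v^++C\Big(\fint_{Q_1}v^++b\Big)
\end{equation}
whenever $v$ is bounded and \eqref{star} holds in $Q_1$.

Let $H=\sup_{Q_1}v^++b$, which we may assume positive, and let $\sigma=1/(32n)$. Since $h(s,\xi)\le|\xi|/|s|$, the local maximum principle gives
\[
v\le N:=C\Big(\fint_{Q_1}v^++b\Big)\quad\text{in }Q_{3/4}\cap\{|x_1-a|\ge\sigma\}.
\]
We may therefore assume $|a|<\sigma$. Write $x=(x_1,x')$ and set
\begin{gather*}
\Omega=\{|x_1-a|<\sigma,\ |x'|<\tfrac14,\ -\tfrac1{16}<t\le0\},\\
\varphi=H\big(16|x'|^2-16t-32n(x_1-a)^2\big).
\end{gather*}
In $\Omega$ we have $|D\varphi|\le10H$ and $\varphi_t-\Delta\varphi-\eps\|D^2\varphi\|\ge16H>b$. By \eqref{bend}, the maximum of $v-\varphi-\psi_{20H}$ is attained on the parabolic boundary of $\Omega$. There it is at most $N+6\sigma H$. As $\varphi+\psi_{20H}\le0$ at the origin, \eqref{half} follows.

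(ii) By (i), the functions $v_j/B_j$ are locally bounded above. Their upper half-relaxed limit $V^*$ equals $V$ almost everywhere. Suppose that $V^*-\varphi$ has a strict local maximum. Take $\Lambda>2\sup|D\varphi|$ near that point. Since $\psi_{\Lambda B_j}/B_j\to0$ locally uniformly, $v_j-B_j\varphi-\psi_{\Lambda B_j}$ has local maxima converging to it. By \eqref{bend}, $\varphi_t-\Delta\varphi\le0$ there. Thus $V^*$ is a locally integrable viscosity subsolution of the heat equation, and hence a distributional one.
\end{proof}

\subsection{A radial corrector}
Let $1\le k\le n$, $\eps>0$ and $\eta>0$. Write $x=(y,z)\in\R^k\times\R^{n-k}$, $r=|y|$, and $\nu_r=\nu\cdot(y/r,0)$.

\begin{lemma}\label{cor}
There is a smooth function $\Psi$ on $\R^n$, depending only on $r$, with $\Psi(1)=0$ and the following properties. Put $S=-\Psi'(1)$ and $\omega=\eta^2/(r^2+\eta^2)$.
\begin{enumerate}[label=\rm(\roman*)]
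\item $|D\Psi|\le2\eps\eta$, $S\ge\eps\eta^2/(1+\eta^2)$, and
\[
S\min\{r,1/r\}\le-\Psi'(r)\le S\max\{r,1/r\}.
\]
\item $|L_\nu\Psi|\le(n+2)\eps\omega$ for every unit vector $\nu$.
\item Given $s_0>0$, if $\eps$ is small in terms of $s_0$, then $L_\nu\Psi\ge\eps\omega/2$ wherever $r\le s_0\eta$ or $\nu_r^2\ge3/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=r/\eta$, so that $\omega=1/(1+s^2)$. Let $\Psi'(r)=-\eps\eta\,g(s)$, where
\[
g(s)=\begin{cases}
\arctan s,&k=1,\\[2pt]
\dfrac{1-(1+s^2)^{-\eps}}{\eps s}=\displaystyle\frac1s\int_0^{s^2}\frac{d\sigma}{(1+\sigma)^{1+\eps}},&k=2,\\[8pt]
s/(1+s^2),&k\ge3 .
\end{cases}
\]
In each case $g$ is smooth and odd. For $s>0$ we have $s/(1+s^2)\le g\le2$, the function $sg$ increases, and $g/s$ decreases. This gives (i).

The matrix $-D_y^2\Psi/\eps$ has the radial eigenvalue $g'$, and the eigenvalue $g/s$ with multiplicity $k-1$. If $k\ne2$, these eigenvalues are at most $\omega$ in modulus and their sum lies in $[\omega,k\omega]$. Then (ii) and (iii) hold for all $\nu$.

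If $k=2$, let $\nu_\theta$ be the angular component of $\nu$, and let $\vartheta=(1+s^2)^{-\eps}$. Then
\[
\eps^{-1}L_\nu\Psi=2(1-\eps\nu_r^2)\,\vartheta\,\omega+(\nu_r^2-\nu_\theta^2)\frac{1-\vartheta}{s^2}.
\]
Note that $(1-\vartheta)\omega\le(1-\vartheta)/s^2\le\min\{\omega,\eps\}$. This gives (ii). If $\nu_r^2\ge3/4$, the right-hand side is at least $\vartheta\omega+(1-\vartheta)\omega/2\ge\omega/2$. If $s\le s_0$, it is at least $2(1-\eps)\vartheta\omega-\eps$, which exceeds $\omega/2$ for small $\eps$.
\end{proof}

\subsection{The compactness alternative}

\begin{proposition}\label{comp}
Let $\sigma_j\to0$. Let $u_j$ satisfy $\|u_j\|_*<\infty$ and solve \eqref{eq} in $Q_{1/\sigma_j}$, with $p=2-\eps_j$ and right-hand side $f_j$. Put $M_j=\M[u_j]$, $M_j'=\M[Tu_j]$ and $E_j=E[u_j]$. Assume that $E_j>0$ and
\begin{equation}\label{small}
0\le\eps_j\le\sigma_j,\qquad\|f_j\|_\infty\le\sigma_jE_j,\qquad|Du_j(0)|\le\sigma_j(\|M_j\|+E_j).
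\end{equation}
Then, along a subsequence, one of the following holds:
\begin{enumerate}[label=\rm(\alph*)]
\item $\limsup_j\,(\|M_j'\|-\|M_j\|)/E_j<0$;
\item $(u_j-\Pi u_j)/E_j\to0$ in $L^1(Q_R)$ for every $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We pass to subsequences freely and omit the index $j$. Constants may depend on the sequence, but not on $j$. Write
\[
U=\Pi u=c+\ell\cdot x+\tau t+\tfrac12\langle Mx,x\rangle,\qquad w=u-U .
\]
Then
\begin{equation}\label{rough}
|w_t-\Delta w-(\tr M-\tau)|\le\eps\|D^2w\|+\eps\|M\|+\|f\|_\infty .
\end{equation}
Suppose first that $\eps\|M\|/E\to0$. By Lemma \ref{lin}, $(\tr M-\tau)/E$ is bounded, and $w/E$ converges uniformly on each $Q_R$ to a function $W$ with $W_t-\Delta W$ constant. By \eqref{liou}, $W=0$, and (b) holds. From now on we assume $E\le C\eps\|M\|$.

\medskip\noindent\textit{Step 1. Normalization.}
Changing the sign of $u$, we may assume $\|M'\|=\lambda_{\max}(M')$. By \eqref{triv}, $\lambda_{\max}(M)/\|M\|\to1$. After a multiplication and a rotation,
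\[
M=\operatorname{diag}(\lambda_1,\dots,\lambda_n)\to\bar M,\qquad1=\lambda_1\ge\dots\ge\lambda_n\ge-2,\qquad E\le C\eps .
\]
Put $\kappa=\tr M-\tau-\eps$. By \eqref{rough} and Lemma \ref{lin}, $|\kappa|+|Dw(0)|\le C\eps$. Hence $\ell=Du(0)-Dw(0)\to0$.

Let $k$ be the multiplicity of the eigenvalue $1$ of $\bar M$, and write $x=(y,z)\in\R^k\times\R^{n-k}$. The affine map $D_yU$ depends only on $y$ and vanishes at a point $y_*\to0$. The affine map $\zeta:=D_zU$ depends only on $z$. Put
\[
r=|y-y_*|,\qquad d=1-\lambda_k\to0,\qquad\eta=|\zeta(0)|+\|D\zeta\|\le C .
\]
Let $\Psi$, $S$, $\omega$ be given by Lemma \ref{cor}, centred at $y_*$. If $\eta=0$, let all three be $0$. We shall divide by
\[
B:=E+|\kappa|+\eps d+S\to0 .
\]

For a unit vector $\nu=(\nu_y,\nu_z)$ let $m(\nu)=1-\langle M\nu,\nu\rangle$. There is $c_1>0$ with
\begin{equation}\label{m}
c_1|\nu_z|^2\le m(\nu)\le d+3|\nu_z|^2 .
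\end{equation}
In the viscosity sense,
\begin{equation}\label{weq}
L_\nu w=\kappa+\eps\,m(\nu)+f,\qquad\nu\text{ a direction of }DU+Dw .
\end{equation}

\medskip\noindent\textit{Step 2. Three subsolutions.}
We show that, for large $j$, each of the following functions satisfies \eqref{star} with $a=(y_*)_1$ and $\delta=O(\eps)$:
\begin{enumerate}[label=(\arabic*)]
\item $\kappa t-w$ in any $Q_R$, with $b=\|f\|_\infty$;
\item $w-\kappa t-A\Psi$ in any $Q_R$, for some $A=A(R)$, with $b=\eps d+\|f\|_\infty$;
\item if $\eta>0$: $a_0\Psi+\kappa t-w$ in $\{|y|<1\}\times Z\times(-1,0)$, for some $a_0>0$ and some ball $Z\subset\R^{n-k}$, with $b=\|f\|_\infty$.
\end{enumerate}
Since $r\ge|x_1-a|$, it suffices to obtain \eqref{star} with $h(r,\cdot)$ in place of $h(x_1-a,\cdot)$. Statement (1) holds because $m\ge0$.

For (2), let $\varphi$ touch the function from above. By \eqref{weq},
\[
L_\nu\varphi\le\eps\,m(\nu)-AL_\nu\Psi+f
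\]
for a direction $\nu$ of $\xi=DU+AD\Psi+D\varphi$. Put $R_1=R+2$ and $A=606R_1^2$. If $|D\varphi|\ge r/10$, then $h(r,D\varphi)\ge1/100$ and $\eps m-AL_\nu\Psi\le C\eps$, which is enough.

Now let $|D\varphi|<r/10$. For large $j$ we have $2A\eps\le1$ and $d\le1/10$. Therefore
\[
|\xi-(y-y_*,0)|\le r/5+R_1\eta,\qquad|\xi_z|\le R_1\eta+|D\varphi| .
\]
If $r\ge10R_1\eta$, it follows that $\nu_r^2\ge3/4$, $|\xi|\ge r/2$ and $|\nu_z|^2\le16R_1^2\omega+8h(r,D\varphi)$. If $r<10R_1\eta$, then $|\nu_z|^2\le1\le101R_1^2\omega$. In both cases Lemma \ref{cor}(iii) gives $L_\nu\Psi\ge\eps\omega/2$. By \eqref{m},
\[
\eps\,m(\nu)-AL_\nu\Psi\le\eps d+24\eps\,h(r,D\varphi).
\]
This proves (2).

For (3), note that $\zeta/\eta$ converges to a nonzero affine map. So there are $c_2\in(0,1)$ and a ball $Z$ with $|\zeta|\ge2c_2\eta$ on $Z$. If $\varphi$ touches the function from above, then
\[
L_\nu\varphi\le a_0L_\nu\Psi-\eps\,m(\nu)-f
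\]
for a direction $\nu$ of $\xi=DU+a_0D\Psi-D\varphi$. Take $a_0\le1$. If $|D\varphi|\ge c_2\eta$, then $\omega\le c_2^{-2}h(r,D\varphi)$, and Lemma \ref{cor}(ii) is enough. Otherwise $|\xi_z|\ge c_2\eta$ and $|\xi|\le r+C\eta$. By \eqref{m}, $m(\nu)\ge c_3\omega$ with $c_3>0$ independent of $a_0$. Then $a_0L_\nu\Psi-\eps m(\nu)\le0$ if $(n+2)a_0\le c_3$. This proves (3).

\medskip\noindent\textit{Step 3. Passage to the limit.}
We have $\|w/B\|_*\le1$ and, by Lemma \ref{cor}(i), $|\Psi|/B\le|\log r|+r^2$. Lemma \ref{hyp}(i), applied to (1) and (2), yields
\begin{equation}\label{ui}
-C_R\le w/B\le C_R(1+|\log r|)\quad\text{in }Q_R .
\end{equation}

Consider the nonnegative quadratic polynomial
\[
q(x):=\eps\sum_{i=1}^n(1-\lambda_i)(\lambda_ix_i+\ell_i)^2 .
\]
It satisfies $q=\eps\,m(DU/|DU|)\,|DU|^2$ where $DU\neq0$. Its coefficients are bounded by $C\eps(d+\eta^2)\le CB$. Hence $q/B$ converges to a polynomial $\bar q\ge0$.

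If $\nu$ is a direction of $DU+\xi$, then $\big|\nu-DU/|DU|\big|\le2|\xi|/|DU|$. On compact subsets of $\{y\ne0\}$, \eqref{weq} therefore gives
\[
\Big|w_t-\Delta w-\kappa-\frac{q}{|DU|^2}\Big|\le\eps\|D^2w\|+C\eps|Dw|+\|f\|_\infty .
\]
By \eqref{ui} and the Krylov--Safonov estimate, $w/B\to W$ locally uniformly in $\{y\ne0\}$. By \eqref{ui} again, the convergence holds in every $L^1(Q_R)$. Thus $\|W\|_*\le1$ and $\Pi W=0$.

Let $\bar\kappa=\lim\kappa/B$. Lemma \ref{hyp}(ii), applied to (1), shows that
\[
\mu:=W_t-\Delta W-\bar\kappa
\]
is a nonnegative measure on $\R^n\times(-\infty,0)$. It has polynomial growth on the support of $\chi$, because $\|W\|_*\le1$. By stability of viscosity solutions,
\begin{equation}\label{mu}
\mu=\frac{\bar q(x)}{|\bar Mx|^2}\,dx\,dt\quad\text{on }\{y\ne0\}.
\end{equation}

\medskip\noindent\textit{Step 4. The top eigenvalue decreases.}
By \eqref{Tw} and \eqref{duh}, $M'=M+BN$, where
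\[
N\to\int\chi\,D^2G\,d\mu .
\]
Let $e_j$ be a unit top eigenvector of $M'$, and let $e=\lim e_j$. Then
\begin{equation}\label{gain}
\|M'\|-\|M\|\le\langle M'e_j,e_j\rangle-1\le B\big(-\mathcal G+o(1)\big),
\qquad\mathcal G:=-\int\chi\,G_{ee}\,d\mu .
\end{equation}

Since $\lambda_{\max}(M')\ge1-CB$, we have $\langle(I-M)e_j,e_j\rangle\le CB$. Suppose that the $i$-th component of $e$ is nonzero. Then $1-\lambda_i\le CB$. So $i\le k$, and the $i$-th term of $q/B$ tends to $0$. It follows that $\bar Me=e$, that $\{y=0\}\subset e^\perp$, and that $\bar q$ is constant on lines parallel to $e$.

Put $s=x\cdot e$. Then
\[
-G_{ee}=\frac{2|t|-s^2}{4t^2}\,G .
\]
This is positive on $\{y=0\}$. On a line parallel to $e$, the density in \eqref{mu} has the form $F(s)=q_0/(s^2+s_1^2)$ with constants $q_0\ge0$ and $s_1$. Since $G_{ee}$ has integral zero on the line,
\[
-\int G_{ee}F\,ds=\int\frac{2|t|-s^2}{4t^2}\Big(F(s)-F\big(\sqrt{2|t|}\big)\Big)G\,ds .
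\]
The integrand is nonnegative, and it is positive almost everywhere if $q_0>0$. Consequently $\mathcal G\ge0$. Equality holds only if $\bar q\equiv0$ and $\mu=0$ on $\{\chi>0\}$.

\medskip\noindent\textit{Step 5. Conclusion.}
If $\mathcal G>0$, then (a) follows from \eqref{gain} and $B\ge E$.

Suppose that $\mathcal G=0$. The coefficient of $x_k^2$ in $q$ is $\eps d\lambda_k^2$, so $\eps d/B\to0$. We claim that also $S/B\to0$. If not, Lemma \ref{cor}(i) shows that $\Psi/B$ converges to a strictly decreasing function $\bar\Psi$ of $|y|$, in $L^1_{\rm loc}$ and locally uniformly in $\{y\ne0\}$. Lemma \ref{hyp}(ii), applied to (3), gives
\[
-a_0\Delta\bar\Psi\le\mu\quad\text{in }\{|y|<1\}\times Z\times(-1,0).
\]
As $\mu=0$ on $\{\chi>0\}$, the function $\bar\Psi$ is subharmonic in the unit ball of $\R^k$. This is impossible, since radial subharmonic functions are nondecreasing.

Now Lemma \ref{hyp}(ii), applied to (2), gives $\mu\le0$ on $\R^n\times(-\infty,0)$. Hence $\mu=0$, and \eqref{liou} gives $W=0$ and $\bar\kappa=0$. Therefore $E/B\to1$, and (b) holds.
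\end{proof}

\section{One-step monotonicity}\label{S4}

\begin{lemma}\label{step}
There are $\eps_0,\theta\in(0,1)$ and $C$, depending only on $n$, with the following property. Let $0\le\eps\le\eps_0$, let $\|u\|_*<\infty$, and let $u$ solve \eqref{eq} in $Q_{1/\eps_0}$. If
\[
|Du(0)|\le\eps_0\big(\|\M[u]\|+E[u]\big),
\]
then
\[
\|\M[Tu]\|+\theta E[Tu]\le\|\M[u]\|+\tfrac78\theta E[u]+C\|f\|_{L^\infty(Q_{1/\eps_0})}.
\]
\end{lemma}

\begin{proof}
We first examine alternative (b) of Proposition \ref{comp}. Put $w_j=u_j-\Pi u_j$. Then $\Pi Tw_j=o(E_j)$. Also
\[
R^{-5/2}\fint_{Q_R}|Tw_j|=4R^{-5/2}\fint_{Q_{R/2}}|w_j|
\]
is at most $2^{-1/2}E_j$ for $R\ge2$, and is $o(E_j)$ for $1\le R\le2$. By \eqref{Tw}, alternative (b) thus implies
\begin{equation}\label{b}
M_j'-M_j=o(E_j),\qquad E[Tu_j]\le\big(2^{-1/2}+o(1)\big)E_j .
\end{equation}

Call $u$ \emph{$\sigma$-admissible} if it satisfies the hypotheses of Proposition \ref{comp} with $\sigma$ in place of $\sigma_j$. There is $\sigma=\sigma(n)\in(0,1)$ such that every $\sigma$-admissible $u$ satisfies
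\begin{equation}\label{alt}
\|\M[Tu]\|\le\|\M[u]\|-\sigma E[u]\qquad\text{or}\qquad E[Tu]\le\tfrac34E[u].
\end{equation}
Indeed, counterexamples with $\sigma=1/j$ would violate both (a) and \eqref{b}.

Put $\theta=\sigma/C_0$. By (a) and \eqref{b} again, there is $\eps_0\le\min\{\sigma,\eps_1,1/120\}$ such that every $\eps_0$-admissible $u$ satisfies
\begin{equation}\label{almost}
\|\M[Tu]\|\le\|\M[u]\|+\tfrac18\theta E[u].
\end{equation}

Let $u$ be as in the statement. If $\|f\|_\infty\ge\eps_0E[u]$, the conclusion follows from \eqref{triv}, with $C=C_0/\eps_0$. Otherwise $u$ is $\eps_0$-admissible, and hence $\sigma$-admissible. In the first case of \eqref{alt}, use $\theta E[Tu]\le\sigma E[u]$. In the second case, use \eqref{almost}.
\end{proof}

\section{The critical iteration}\label{S5}

In this section $0<\eps\le\eps_0$, and $u$ solves \eqref{eq} with
\[
\|u\|_{L^\infty(Q_1)}+\|f\|_{C^{\alpha,\alpha/2}(Q_1)}\le1 .
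\]
Constants depend only on $n$ and $\alpha$. Fix $X_0=(x_0,t_0)\in Q_{3/4}$. For $i\ge0$ let $r_i=2^{-i}\eps_0/4$, and define
\begin{equation}\label{ui2}
u_i(x,t):=\frac{u(x_0+r_ix,t_0+r_i^2t)-u(X_0)}{r_i^2}-f(X_0)\,t
\end{equation}
in $Q_{1/(4r_i)}$, and $u_i:=0$ elsewhere. Then $u_{i+1}=Tu_i$. The function $u_i$ solves \eqref{eq} in $Q_{1/\eps_0}$ with a right-hand side bounded by $Cr_i^\alpha$. Put
\[
M_i=\M[u_i],\qquad E_i=E[u_i],\qquad V_i=\|M_i\|+\theta E_i .
\]
We have $V_0\le C$. By Lemma \ref{step},
\begin{equation}\label{rec}
V_{i+1}\le V_i-\tfrac\theta8E_i+Cr_i^\alpha\qquad\text{if}\quad|Du_i(0)|\le\eps_0(\|M_i\|+E_i).
\end{equation}

\subsection{The first stopping scale}
Let $i_*\in\{0,1,\dots,\infty\}$ be the first index with $|Du_i(0)|=|Du(X_0)|/r_i>\eps_0$.

\begin{proposition}\label{quad}
For all $(x,t)\in Q_{1/4}$,
\begin{equation}\label{c11}
|u(X_0+(x,t))-u(X_0)-Du(X_0)\cdot x|\le C(|x|^2+|t|).
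\end{equation}
\end{proposition}

\begin{proof}
Let $i<i_*$. If $\|M_i\|+E_i\ge1$, then \eqref{rec} applies. Otherwise $V_{i+1}\le C$ by \eqref{triv}. Since $\sum r_i^\alpha\le C$, we get $V_i\le C$ for all finite $i\le i_*$.

For these $i$, apply Lemma \ref{lin} to $u_i-\Pi u_i$, using \eqref{rough}. It bounds the time coefficient of $\Pi u_i$ and gives
\begin{equation}\label{c1b}
\|u_i-Du_i(0)\cdot x\|_{C^{1+\beta,(1+\beta)/2}(Q_{1/2})}\le C .
\end{equation}
Also $|Du(X_0)|\le C$ by Lemma \ref{lin}. This proves \eqref{c11} if $i_*=\infty$, and at scales above a multiple of $r_{i_*}$ otherwise.

Let $i=i_*<\infty$. By \eqref{c1b}, there is $\rho=\rho(n,\alpha)>0$ such that $|Du_i|\ge\eps_0/2$ in $Q_\rho$. The field $\nu=Du_i/|Du_i|$ has H\"older norm at most $C$ there. So $u_i-Du_i(0)\cdot x$ solves a linear uniformly parabolic equation in $Q_\rho$ with H\"older data. The Schauder estimates give $|D^2u_i|+|\partial_tu_i|\le C$ in $Q_{\rho/2}$. This proves \eqref{c11} at the remaining scales.
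\end{proof}

\subsection{Infinite critical iteration}

\begin{proposition}\label{length}
If $Du(X_0)=0$, then $E_i\to0$ and $M_i$ converges to a matrix $M_\infty$. For every $I\ge0$,
\begin{equation}\label{fl}
\sum_{i\ge I}\big(E_i+\|M_{i+1}-M_i\|\big)\le C\big(V_I-\|M_\infty\|+Cr_I^\alpha\big).
\end{equation}
\end{proposition}

\begin{proof}
Now \eqref{rec} holds for every $i$. Summing it gives $\sum E_i<\infty$. By \eqref{triv}, $\|M_{i+1}-M_i\|\le C_0E_i$. Hence $M_i$ converges and $V_i\to\|M_\infty\|$. Summing \eqref{rec} over $i\ge I$ gives \eqref{fl}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{strata}}\label{S6}

\begin{proof}[Proof of Theorem \ref{main}]
Normalize $u$ as in Section \ref{S5}. Estimate \eqref{c11} holds at every point of $Q_{3/4}$. Taking $x=0$ shows that $u$ is Lipschitz in time. Comparing the tangent planes at two points of one time slice shows that $Du$ is Lipschitz in space. This proves (i).

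Near a point where $Du\ne0$, the Schauder theory shows that $u$ is a classical solution. It remains to treat a critical point $X_0$. By translation and scaling we may assume $X_0\in Q_{1/4}$.

Use formula \eqref{ui2} also for $t>0$ when $t_0<0$. By (i), every subsequence of $(u_i)$ has a further subsequence that converges locally uniformly, together with its spatial gradients. The limit $\bar u$ solves \eqref{eq} with $f=0$ and is Lipschitz in time. It satisfies $\bar u(0)=0$ and $D\bar u(0)=0$.

By Proposition \ref{length}, $\bar u$ agrees for $t\le0$ with an element of $\mathcal P$ whose Hessian is $M_\infty$. Thus
\[
\bar u(x,t)=\tfrac12\langle M_\infty x,x\rangle+\tau t\quad\text{for }t\le0 .
\]
If $M_\infty=0$, the equation gives $\tau=0$. Otherwise, evaluate the equation at an eigenvector $x$ with eigenvalue $\lambda\ne0$. This gives $\tau=\tr M_\infty-\eps\lambda$. Since $\eps>0$, all nonzero eigenvalues coincide. In both cases
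\[
M_\infty=\lambda P,\qquad\tau=(k+p-2)\lambda,
\]
with $P$ an orthogonal projection of rank $k\ge1$. In particular, $\tau$ does not depend on the subsequence.

If $t_0<0$, we must also identify $\bar u$ for $t>0$. Let $\lambda\ne0$, and rotate so that $Px=(y,0)$. The function
\[
v=\bar u/\lambda-\tfrac12|y|^2-(k-\eps)t
\]
satisfies $|v|\le C_\lambda t$ for $t\ge0$. It solves $L_\nu v=\eps|\nu_z|^2$, where $\nu$ is a direction of $(y,0)+Dv$. Since $|\nu_z|^2\le4h(|y|,Dv)$, both $v$ and $-v$ satisfy \eqref{star} with $a=b=0$ and $\delta=4\eps\le 1/30$. If $\lambda=0$, the same is true for $v=\bar u$.

For $\sigma>0$ let $\varphi=\sigma\big(\sqrt{1+|x|^2}+(n+2)t\big)$. Then $|D\varphi|\le\sigma$, inequality \eqref{bend} fails everywhere, and $\varphi+\psi_{2\sigma}\ge\sigma|x|/2$ for $t\ge0$. So on each strip $\R^n\times[0,t_1]$ the maximum of $\pm v-\varphi-\psi_{2\sigma}$ is attained at $t=0$, and it is nonpositive. Letting $\sigma\to0$ gives $v=0$.

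The whole sequence $(u_i)$ therefore converges locally uniformly to the polynomial \eqref{cyl}. Since $r_{i+1}=r_i/2$, this proves (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{strata}]
Apply Theorem \ref{main} to $u(x,t)=v(x)$. This gives the regularity of $v$ and the form of its Hessian at critical points. For the rest we use Whitney's theorem, as Caffarelli did for the obstacle problem \cite{C98}. The statement is local, so we adopt the normalization of Section \ref{S5} and work in $B_{1/4}$.

Write $M_i(x)$, $E_i(x)$, $V_i(x)$ for the quantities based at $(x,0)$. For fixed $i$ they are continuous in $x$. At a critical point, $V_I(x)\to\|D^2v(x)\|$ as $I\to\infty$, and \eqref{fl} gives $\|D^2v(x)\|\le V_I(x)+Cr_I^\alpha$. Hence $\|D^2v\|$ is upper semicontinuous on the critical set. On $\Sigma_k$ it equals $|f|/(k+p-2)$. So the rank is lower semicontinuous on $\{Dv=0,\ f\ne0\}$. It follows that, for $x_0\in\Sigma_k$ and small $\rho$, the set $K=\Sigma_k\cap\overline{B_\rho(x_0)}$ is compact.

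Let $x_m\to\bar x$ in $K$, and let $i_m\to\infty$. Then $\|D^2v(x_m)\|\to\|D^2v(\bar x)\|$. Apply \eqref{fl} at $x_m$, let $m\to\infty$, and then let $I\to\infty$. We obtain
\[
D^2v(x_m)\to D^2v(\bar x),\qquad M_{i_m}(x_m)\to D^2v(\bar x),\qquad E_{i_m}(x_m)\to0 .
\]
The first limit gives the continuity of $P_x$. The other two, with the $C^{1,1}$ bound, give
\[
r_{i_m}^{-1}Dv(x_m+r_{i_m}x)\to D^2v(\bar x)\,x\quad\text{locally uniformly in }x .
\]
Let $x_m'\ne x_m$ be points of $K$ that also tend to $\bar x$. Choose $r_{i_m}$ comparable to $|x_m'-x_m|$. Since $Dv(x_m')=0$, we find
\[
D^2v(x_m)(x_m'-x_m)=o(|x_m'-x_m|).
\]

By Whitney's extension theorem there is $F\in C^1(\R^n;\R^n)$ with $F=0$ and $DF=D^2v$ on $K$. The map $P_{x_0}F$ is a submersion onto the range of $P_{x_0}$ near $x_0$. Its zero set is the required manifold.
\end{proof}

\end{document}
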